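\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pf}{\noindent\textbf{Proof.} }

\newtheorem{thm}{Theorem}[section]
\newtheorem{realization}[thm]{Realization Theorem}
\newtheorem{dimension}[thm]{Dimension Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title[Realization Theorem for stable norms]{Realization Theorem and Dimension Bounds\\ for Stable Norms of $\Z^b$-actions,\\ with Applications to Periodic Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We study the inverse problem for the stable norm of a periodic Riemannian metric. We show that, on any $\Z^b$-covering of a closed manifold of dimension at least $65(k+2)b$, every norm on $\R^b$ is the stable norm of an invariant metric of class $C^k$. For $b\ge2$ this bound is optimal up to a universal factor, and a generic norm is not the stable norm of any $C^\infty$ metric, in any dimension. For continuous metrics, we prove by examples that the least dimension in which all norms occur is exactly $b+1$. As an application, we obtain a converse to the Bounded Distance Theorem, which holds in every finite smoothness class and fails in the class $C^\infty$.

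\section{Introduction}

Let $X$ be a connected manifold on which $\Gamma\cong\Z^b$ acts freely and properly discontinuously, with closed quotient $\bar X$ of dimension $m$. The main example is the torsion free homology covering of a closed manifold $\bar X$, for which $\R^b=\Gamma\otimes\R$ is $H_1(\bar X,\R)$. A Riemannian metric $g$ on $\bar X$, even merely continuous, lifts to a distance $d$ on $X$. Its {\em stable norm} is the norm on $\R^b$ determined by
$$\|\gamma\|_{st}=\lim_{j\to\infty}\frac1j\,d(x_0,\gamma^jx_0),\qquad\gamma\in\Gamma .$$
This norm describes $X$ up to a bounded error. Indeed, the {\em Bounded Distance Theorem} says that, for a free, properly discontinuous, cocompact isometric action of $\Gamma$ on any length space, there is a constant $c$ such that
\begin{equation}\label{bdt}
\|\gamma\|_{st}\le d(x_0,\gamma x_0)\le\|\gamma\|_{st}+c\qquad\text{for all }\gamma\in\Gamma .
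\end{equation}
It is due to Burago \cite{Bur} for metrics on $\R^b$. The general case, with an explicit constant, is proved by Cerocchi and Sambusetti \cite[Theorem 1.1]{CS}.

\vspace{1mm}
The inverse problem asks {\em which norms are stable norms of Riemannian metrics}, cp. \cite{BIK}, \cite{BB}, \cite{JTY}. For smooth metrics on the $2$-torus there are strong restrictions: the unit ball is strictly convex, and it is differentiable at points of irrational slope \cite{Ban2}. In dimension at least $3$, Hedlund's method of thin, fast tubes (\cite{Hed}, \cite{Ban1}) produces every symmetric polytope whose vertices have rational directions, see \cite{BB}, \cite{Jot}, \cite{JTY}. These polytopes are dense among symmetric convex bodies, but one cannot pass to the limit, since the metrics need not converge. Burago, Ivanov and Kleiner \cite{BIK} constructed $C^k$ metrics on tori of large dimension whose stable norm is not differentiable at a given typical irrational direction. To our knowledge, it was not known whether every norm occurs, in any dimension and in any class $C^k$. We prove:

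\begin{realization}\label{main}
Let $k\ge0$ be an integer, and assume that $m\ge65(k+2)b$. Then every norm on $\R^b$ is the stable norm of some Riemannian metric of class $C^k$ on $\bar X$.
\end{realization}

\noindent Thus, if the dimension of a closed manifold is at least $65(k+2)$ times its first Betti number, then every norm on its first real homology group is the stable norm of a $C^k$ metric. There is no other assumption on the manifold or on the norm.

\vspace{1mm}
The proof loosely resembles the scheme of \cite{CS}, read backwards. In that paper, a map defined on an orbit is extended to a Lipschitz map $X\to\R^b$. Geodesics are sent to $\R^b$ and cut there; the pieces are translated and glued again, and the dilatation of the map controls the loss at the joints, at all scales. Here we start from the straight lines of $\R^b$. We cut them at a geometric sequence of scales and translate the pieces into one compact region of $\bar X$. We place them so that the map sending each piece back to its line extends to $X$ with dilatation {\em exactly one}. Then no cutting and regluing can produce a shortcut.\footnote{The halving lemma of Burago and Perelman, used in \cite{CS} to choose the cuts, is not needed for this. It enters only through (\ref{bdt}), in \S3 and \S5.}

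The extension is a map in the style of Whitney's example \cite{Whi}: it has rank one on a set which it maps onto $\R^b$. The relevance of such maps to minimal geodesics is known from \cite{BIK} and \cite{Mat}. The form of our metric is borrowed from Ma\~n\'e's Lagrangians \cite{Man}. The new point is a coding which treats all directions at once and varies slowly enough to be of class $C^k$.

\vspace{1mm}
Some bound on the dimension is necessary. Call $v\in\R^b$ {\em totally irrational} if its coordinates in a basis of $\Gamma$ are independent over $\Q$. Call it a {\em vertex} of a unit ball if the ball has $b$ linearly independent supporting functionals at $v$. We endow the set of norms on $\R^b$ with the complete metric $\sup_{x\ne0}\big|\log(\|x\|/\|x\|')\big|$.

\begin{dimension}\label{dim}
Let $b\ge2$.

\noindent (i) If $m\le b$, the stable unit ball of a continuous metric on $\bar X$ has no totally irrational vertex.

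\noindent (ii) If $k\ge1$ and $m<k(b-1)/2$, the norms which are linearly isometric to the stable norm of a $C^k$ metric on $\bar X$ form a meagre set.

\noindent Moreover, a generic norm on $\R^b$ is not linearly isometric to the stable norm of any $C^\infty$ metric, whatever the closed manifold and the covering.
\end{dimension}

\noindent Assertion (i) is close to the Sard-type obstruction of \cite{BIK} for $C^3$ metrics on tori, and to \cite{TY} for continuous metrics in dimension two. Assertion (ii) is a comparison of two classical entropy estimates.

In \S4 we show that a single extra dimension removes the obstruction (i).

\begin{thm}\label{cont}
Assume that $\bar X$ contains an embedded $b$-torus, with a nowhere vanishing normal vector field, whose fundamental group injects into $\Gamma$. Then every norm on $\R^b$ is the stable norm of a continuous Riemannian metric on $\bar X$.
\end{thm}

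Let $m_k(b)$ be the least dimension of a closed manifold with first Betti number $b\ge2$ on which every norm on $H_1$ is the stable norm of a $C^k$ metric. Since $\max\{b+1,\,k(b-1)/2\}\ge(k+1)b/5$, the three theorems and the examples of \S4 give
$$m_0(b)=b+1,\qquad\tfrac15(k+1)b\le m_k(b)\le130(k+1)b,\qquad m_\infty(b)=\infty .$$
We do not find the exact value of $m_k(b)$ for $k\ge1$. Nor do we describe the stable norms that occur below this dimension, for instance on the torus $T^b$ itself.

\vspace{1mm}
Finally, in \S5 we compare Riemannian metrics with arbitrary periodic metrics. Recall that periodic graphs only approximate polyhedral norms, cp. \cite{BI}.

\begin{thm}\label{periodic}
(i) Let $\Gamma$ act freely, properly discontinuously and cocompactly by isometries on a length space $Y$, and let $m\ge65(k+2)b$. Then there is a $C^k$ metric on $\bar X$ such that $|d(x_0,\gamma x_0)-d_Y(y_0,\gamma y_0)|$ is bounded on $\Gamma$. In particular, every $b$-dimensional normed space lies at finite Gromov--Hausdorff distance from $X$, for a suitable invariant $C^k$ metric.

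\noindent (ii) For $b\ge2$, some $b$-dimensional normed space lies at infinite Gromov--Hausdorff distance from every $\Z^b$-covering of a closed $C^\infty$ Riemannian manifold.
\end{thm}

\section{Realization Theorem}

Fix a norm $\|\cdot\|$ on $\R^b$, with unit ball $K$. A {\em position form} is an $\R^b$-valued $1$-form $\omega$ on $\bar X$ whose lift is $dU$, for a $C^1$ map $U:X\to\R^b$ with $U(\gamma x)=U(x)+\gamma$. Smooth position forms exist, by a partition of unity. Adding an exact form to a position form gives another one.

\begin{lem}\label{calib}
Let $g$ be a continuous metric and $\omega$ a position form.

\noindent (i) If $\|\omega(\xi)\|\le|\xi|_g$ for all tangent vectors $\xi$, then $\|\cdot\|\le\|\cdot\|_{st}$.

\noindent (ii) If a curve $c:[0,\infty)\to\bar X$ has $\omega(\dot c)\equiv v$ and $|\dot c|_g\le L$, then $\|v\|_{st}\le L$.
\end{lem}

\pf In case (i) the map $U$ is $1$-Lipschitz, so $\|\gamma\|\le d(x_0,\gamma x_0)$ for all $\gamma$. In case (ii), lift $c$ to $X$ and choose $\gamma_Tx_0$ at bounded distance from $c(T)$. Then $\gamma_T=Tv+O(1)$ and $\|\gamma_T\|_{st}\le LT+O(1)$. $\Box$

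\vspace{2mm}
We choose coordinates on $\R^b$ in which $2\Gamma=\Z^b$. We write $|\cdot|$ for the sup norm on coordinate spaces. After multiplying the norm by a constant, we may assume that $K\subset[-\frac14,\frac14]^b$. Let $K_0$ be the set of points of $K$ with dyadic rational coordinates, and put
$$s=k+2,\qquad q=4^s\ge16,\qquad\varepsilon_j=q^{-j-3}\quad(j\ge0).$$

\noindent{\em Cutting the lines.} For $v\in K_0$ we define continuous maps $P_j^v:\R\to\R^b$, affine between consecutive points of $q^j\Z$ (the {\em nodes} of level $j$). For large $j$ we have $q^jv\in\varepsilon_j\Z^b$, and we set $P_j^v(t)=tv$. Going downwards, we set
$$P_j^v(t)=\varepsilon_j\big\lfloor P^v_{j+1}(t)/\varepsilon_j\big\rfloor\qquad\text{for }t\in q^j\Z,$$
the integer part being taken in each coordinate. Then $|P^v_j-P^v_{j+1}|\le\varepsilon_j$ everywhere, so
\begin{equation}\label{close}
|P_j^v(t)-tv|\le2\varepsilon_j\qquad\text{for all }t\in\R .
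\end{equation}
In particular $|P_0^v(i+1)-P_0^v(i)|<\frac12$ for $i\in\Z$. Hence the {\em label}
$$a^v(i)=\lfloor P^v_0(i+1)\rfloor-\lfloor P^v_0(i)\rfloor$$
belongs to $\mathcal A=\{-1,0,1\}^b$. We fix a bijection $\iota:\mathcal A\to\{1,\dots,3^b\}$.

\vspace{2mm}
\noindent{\em Coding the pieces.} The {\em word} $w_j^v(i)$ is the list of the base $4$ digits of the following residues:
\begin{itemize}
\item the residue of $i$ modulo $q$;
\item the residues modulo $q^3$ of the coordinates of $P_j^v((i+l)q^j)/\varepsilon_j$, for $-2\le l\le2$.
\end{itemize}
So $w_j^v(i)\in\{0,1,2,3\}^B$, with $B=(15b+1)s$. Notice that these residues do not change when $P_j^v$ is translated by a vector of $\Z^b$.

Fix a smooth $\varphi:\R\to[0,1]$, equal to $0$ on $(-\infty,\frac18]$ and to $1$ on $[\frac38,\infty)$. For $t=(i+\theta)q^j$ with $i\in\Z$ and $0\le\theta<1$, write $w=w_j^v(i)$ and $w^+=w_j^v(i+1)$, and set
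$$D_j^v(t)=\Big(w+\varphi(\theta)(w^+-w),\ \ w+\varphi(\theta-\tfrac12)(w^+-w)\Big)\in[0,3]^{2B}.$$
This is a smooth function of $t$, and its $r$-th derivative is $O(q^{-jr})$. Its two halves never move at the same time: if $\theta\le\frac12$ the second half equals $w$, and if $\theta>\frac12$ the first half equals $w^+$. We call this the {\em frozen word} of level $j$ at time $t$.

For $t=i+\theta$ with $i\in\Z$ and $0\le\theta<1$, we also set
\begin{align*}
y_0^v(t)&=(1-\varphi(\theta))\,\iota(a^v(i-1))+\varphi(\theta)\,\iota(a^v(i)),\\
W^v(t)&=tv-\lfloor P_0^v(i)\rfloor-\varphi(\theta-\tfrac12)\,a^v(i).
\end{align*}
Since $4B+2\le65bs\le m$, we can define
$$y^v=\Big(y_0^v,\ \sum_{j\text{ even}}4^{-j}D_j^v,\ \sum_{j\text{ odd}}4^{-j}D_j^v,\ 0,\dots,0\Big):\ \R\longrightarrow[1,3^b]\times[0,4]^{m-2}.$$
The maps $y^v$ and $W^v$ are smooth. They and each of their derivatives are bounded, uniformly in $v$. The curve $c^v(t)=(t\bmod1,\,y^v(t))$ in $\R/\Z\times\R^{m-1}$ is the {\em strand} of $v$. We let $\Lambda$ be the closure of the union of all the strands.

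The next lemma is the heart of the proof. It says that strands which pass close to each other have much closer velocities, and come from much closer lines.

\begin{lem}\label{sep}
Let $v,v'\in K_0$, $t\in\R$, $\tau\in\Z$, and $\rho=|y^{v'}(t+\tau)-y^v(t)|$. For every $r\ge0$,
$$\big|\partial^{r+1}y^{v'}(t+\tau)-\partial^{r+1}y^v(t)\big|+\big|\partial^rW^{v'}(t+\tau)-\partial^rW^v(t)\big|\le C\rho^s,$$
where $C$ depends only on $r,k,b$.
\end{lem}

\pf Let $i_j=\lfloor t/q^j\rfloor$ and $I_j=[(i_j-1)q^j,(i_j+2)q^j]$, and put
$$\delta_j(u)=P_j^{v'}(u+\tau)-P_j^v(u).$$
We say that there is a {\em match at level $j$} if $q^{j+1}$ divides $\tau$ and $\delta_j$ is equal on $I_j$ to a constant $z\in\Z^b$.

\vspace{1mm}
{\em Step 1: consequences of a match.} Suppose that there is a match at level $j\ge1$. The nodes $(i_{j-1}+l)q^{j-1}$, for $-2\le l\le3$, lie in $I_j$. Rounding commutes with integer translations, so $\delta_{j-1}=z$ at these nodes. Hence there is a match at level $j-1$, with the same $z$. Moreover, the two words which define $D_{j-1}^v$ at $t$ equal those which define $D^{v'}_{j-1}$ at $t+\tau$. So these two functions have the same derivatives of all orders there.

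If there is a match at level $0$, the labels $a^v(i_0-1),a^v(i_0)$ equal the corresponding labels of $v'$. Thus, for $u\in[i_0,i_0+1]$,
\begin{equation}\label{ell}
y_0^{v'}(u+\tau)=y_0^v(u),\qquad W^{v'}(u+\tau)-W^v(u)=\ell(u),
\end{equation}
where $\ell(u)=(u+\tau)v'-uv-z$. By (\ref{close}), a match at level $j$ also gives
\begin{equation}\label{slope}
|\ell|\le4\varepsilon_j\ \text{ on }I_j,\qquad|\dot\ell|\le\tfrac83\,\varepsilon_jq^{-j}.
\end{equation}

{\em Step 2: the frozen word detects the first mismatch.} Suppose that there is a match at every level $j<J$. Then $q^J$ divides $\tau$, so the same half of $D_J$ is frozen at $t$ and at $t+\tau$. We claim that, if the two frozen words are equal, then there is a match at level $J$.

The first residue in the words shows that $q$ divides $\tau/q^J$. Both $w_J^v(i_J)$ and $w_J^v(i_J+1)$ record the four nodes of $I_J$. Therefore $\delta_J\in q^3\varepsilon_J\Z^b$ at these nodes.

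If $J=0$, the values of $\delta_0$ at the four nodes are integral, and consecutive ones differ by less than $1$. So they are equal, as claimed. If $J\ge1$, we use (\ref{slope}) at level $J-1$. Every point of $I_J$ is within $2q^J$ of $t$, so on $I_J$ we have
$$|\ell|\le4\varepsilon_{J-1}+\tfrac{16}3q\,\varepsilon_{J-1}\le6q^2\varepsilon_J,\qquad|\delta_J-z|\le(6q^2+4)\varepsilon_J<q^3\varepsilon_J .$$
As $z\in\Z^b\subset q^3\varepsilon_J\Z^b$, this forces $\delta_J=z$ at the four nodes. The claim follows.

\vspace{1mm}
{\em Step 3: the estimate.} If there is a match at all levels, the left-hand side in the lemma vanishes, by Step 1. Otherwise, let $J$ be the first level without a match. By Step 2, some coordinate of $D_J^{v'}(t+\tau)-D_J^v(t)$ has absolute value at least $1$. By Step 1, the terms of level $j\le J-2$ in $y^{v'}(t+\tau)$ and $y^v(t)$ agree. Looking at the sum over the levels with the parity of $J$, we get
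$$\rho\ge4^{-J}-3\sum_{l\ge1}4^{-J-2l}=\tfrac45\,4^{-J}.$$
If $J=0$ we are done, since all the derivatives are bounded. If $J\ge1$, then (\ref{ell}) and (\ref{slope}) bound the difference of the $W$-terms by $Cq^{-J}$. Only the levels $j\ge J-1$ contribute to the difference of the $y$-terms, which is therefore at most $C\sum_{j\ge J-1}q^{-j}\le C'q^{-J}$. Finally, $q^{-J}=(4^{-J})^s\le(\frac54\rho)^s$. $\Box$

\vspace{2mm}
We now extend the velocities and the maps $W^v$ off the strands. We use Whitney's theorem in the following form \cite[Ch.~VI, Theorem 4]{Ste}. Let $(T_z)_{z\in S}$ be polynomials of degree at most $s-1$, indexed by a set $S\subset\R^m$. Assume that, for $|\alpha|\le s-1$, the numbers $\partial^\alpha T_z(z)$ are bounded and
\begin{equation}\label{whitney}
|\partial^\alpha(T_z-T_{z'})(z')|\le C|z-z'|^{s-|\alpha|}\qquad(z,z'\in S).
\end{equation}
Then some function of class $C^{s-1,1}$ on $\R^m$ has Taylor polynomial $T_z$ at each $z\in S$.\footnote{The set $S$ need not be closed, because the data extend to its closure by uniform continuity.}

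\begin{lem}\label{ext}
There are maps $V:\R/\Z\times\R^{m-1}\to\R^{m-1}$ and $W:\R/\Z\times\R^{m-1}\to\R^b$ of class $C^{k+1,1}$ with the following property. At each point $c^v(t)$, their Taylor polynomials of degree $k+1$ do not involve $y$, and they equal those of $\dot y^v$ and $W^v$ at $t$.
\end{lem}

\pf Let $F^v$ denote $\dot y^v$ or $W^v$. Let $S\subset\R\times\R^{m-1}$ be the preimage of the union of the strands. For $z=(t+l,y^v(t))\in S$, with $l\in\Z$, let $T_z$ be the Taylor polynomial of $F^v(\,\cdot-l)$ at $t+l$, regarded as a polynomial in $m$ variables. It is well defined, by Lemma \ref{sep} with $\rho=0$.

We check (\ref{whitney}). Only derivatives in the first variable matter, and we may assume that $|z-z'|\le1$. Let $z''$ be the point of the lifted strand through $z$ having the same first coordinate as $z'$. The strands are uniformly Lipschitz, so $|z''-z'|\le C|z-z'|$. By Taylor's formula along the strand,
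$$|\partial_t^r(T_z-T_{z''})(z')|\le C|z-z'|^{s-r}.$$
By Lemma \ref{sep},
$$|\partial_t^r(T_{z''}-T_{z'})(z')|\le C|z''-z'|^s .$$
Adding these gives (\ref{whitney}), so an extension $F$ exists. To make it periodic, replace it by $\sum_l\chi(t+l)F(t+l,y)$, where $\chi$ is smooth, compactly supported, and $\sum_l\chi(t+l)=1$. This does not change the Taylor polynomials on $S$. $\Box$

\vspace{2mm}
It remains to put the strands into $\bar X$. Let $H\subset\R/\Z\times\R^{m-1}$ be the union of the box and of the $3^b$ handles
\begin{align*}
H_*&=[-\tfrac18,\tfrac12]\times[-1,3^b+1]\times[-1,5]^{m-2},\\
H_a&=[\tfrac12,\tfrac78]\times[\iota(a)-\tfrac14,\iota(a)+\tfrac14]\times[-\tfrac12,\tfrac92]^{m-2},\qquad a\in\mathcal A .
\end{align*}
The compact set $\Lambda$ lies in the interior of $H$. During the time interval $[i,i+1]$, the strand $c^v$ runs through the handle $H_{a^v(i)}$. Let $\beta$ be the smooth closed form on $H$ which vanishes on $H_*$ and equals $a\,\dot\varphi(t-\frac12)\,dt$ on $H_a$.

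\begin{lem}\label{emb}
The interior of $H$ embeds smoothly in $\bar X$, in such a way that some smooth position form $\omega_0$ coincides with $\beta$ near $\Lambda$.
\end{lem}

\pf Embed $H_*$ in a coordinate chart. Since $a\in2\Gamma$, the class $a$ is represented by the square of a loop, hence by a loop which preserves the orientation. As $m\ge3$, we can realize these loops by disjoint embedded arcs outside $H_*$, joining the centres of the attaching faces of the handles and closed up inside $H_*$. The loops preserve the orientation, so the coordinate framings at the two ends of each arc extend along it. Thickening the arcs gives the embedding.

These loops generate the homology of $H$, and $\beta$ has period $a$ on the loop through $H_a$. So any smooth position form differs from $\beta$, on the interior of $H$, by an exact form $dw$. We subtract $d(\chi w)$ from it, where $\chi$ is a cut-off function equal to $1$ near $\Lambda$. $\Box$

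\subsection{End of the proof of Theorem \ref{main}}
Cut off $W$ outside a neighbourhood of $\Lambda$ in $H$, and consider the position form
$$\omega=\omega_0+dW,$$
which is of class $C^{k,1}$. By Lemma \ref{ext} and the definition of $W^v$, its Taylor polynomial of degree $k$ at any point of the strand $c^v$ is the constant form $v\,dt$. In particular $\omega(\dot c^v)\equiv v$. Moreover, at a point $z$ near $\Lambda$, there is $v\in K_0$ such that
$$\omega=v\,dt+O\big(\dist(z,\Lambda)^{k+1}\big)\qquad\text{if }z\notin\Lambda .$$

Let $g_1$ be a $C^k$ metric on $\bar X$ which, near $\Lambda$, is given by
$$g_1=dt^2+\sum_l(dy_l-V_l\,dt)^2 .$$
The strands have unit speed for $g_1$, and $|dt(\xi)|\le|\xi|_{g_1}$ near $\Lambda$. Since $\|v\|\le1$ on $K_0$, we obtain
\begin{equation}\label{almost}
\|\omega_z(\xi)\|\le\big(1+C\dist(z,\Lambda)^{k+1}\big)\,|\xi|_{g_1}
\end{equation}
near $\Lambda$, and on $\Lambda$ itself by continuity. By compactness, (\ref{almost}) holds on all of $\bar X$ with a larger $C$.

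Let $\Delta$ be a regularized distance to $\Lambda$ \cite[Ch.~VI, Theorem 2]{Ste}. This is a function comparable to $\dist(\cdot,\Lambda)$ and smooth off $\Lambda$, with $|\partial^\alpha\Delta|\le C_\alpha\Delta^{1-|\alpha|}$. Then $\Delta^{k+1}$ is of class $C^k$, and so is the metric
$$g=(1+A\Delta^{k+1})^2g_1 .$$
For a large constant $A$, inequality (\ref{almost}) gives $\|\omega(\xi)\|\le|\xi|_g$ everywhere. Hence $\|\cdot\|\le\|\cdot\|_{st}$, by Lemma \ref{calib}(i). On the other hand $g=g_1$ on $\Lambda$, so Lemma \ref{calib}(ii) gives $\|v\|_{st}\le1$ for all $v\in K_0$. As $K_0$ is dense in $K$, the two norms are equal. $\Box$

\section{Smoothness and dimension}

\subsection{Proof of the Dimension Theorem, irrational vertices}
Let $g$ be continuous, and suppose that $v$ is a totally irrational vertex of its stable unit ball. Let $p_1,\dots,p_b$ be independent functionals of dual norm $1$ with $p_i(v)=1$. As in \cite{CS}, we extend them from the orbit of $x_0$ by the formula
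$$u_i(x)=\inf_{\gamma\in\Gamma}\big(p_i(\gamma)+d(x,\gamma x_0)\big).$$
By (\ref{bdt}) we have $u_i(x_0)=0$. The function $u_i$ is $1$-Lipschitz, and $u_i(\gamma x)=u_i(x)+p_i(\gamma)$. So the equations $p_i\circ U=u_i$ define an equivariant Lipschitz map $U:X\to\R^b$.

Let $Z$ be the set of points $c(0)$, where $c:\R\to X$ runs over the $1$-Lipschitz curves such that $U(c(t))=U(c(0))+tv$ for all $t$. This set is closed and invariant.

We show that $Z$ is not empty. Choose $\gamma_T\in\Gamma$ at bounded distance from $Tv$, and a minimizing unit speed curve $c_T$ from $x_0$ to $\gamma_Tx_0$. By (\ref{bdt}) its length is $T+O(1)$. Each $u_i$ also increases by $T+O(1)$ along it. Thus the nondecreasing function
$$t\longmapsto\sum_i\big(t-u_i(c_T(t))\big)$$
has total variation $O(1)$. On some subinterval of length about $\sqrt T$, its variation is $O(1/\sqrt T)$. We translate the midpoints of these subarcs into a compact set and pass to a limit. This gives a curve as in the definition of $Z$.

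The set $U(Z)$ is closed, by cocompactness. It contains a translate of $\R v+\Gamma$, which is dense by Kronecker's theorem. So $U(Z)=\R^b$. If $m<b$ this is impossible, because $U$ is Lipschitz.

Suppose now that $m=b$, and that $U$ is differentiable at a point $x=c(0)$ of $Z$. In a chart, let $\xi$ be a limit point of $(c(t)-x)/t$ as $t\to0^+$. Since $g$ is continuous, we have $|\xi|_g\le1$ and $|du_i|_g\le1$ at $x$, while $du_i(\xi)=1$. It follows that $du_i=g(\xi,\cdot)$ for every $i$, so $dU$ has rank $1<b$ at $x$. By Rademacher's theorem and the area formula, $U(Z)$ has measure zero. This is a contradiction. $\Box$

\subsection{Proof of the Dimension Theorem, generic norms}
We first recall a lower bound in the manner of \cite{Bro}. Every nonempty open set of norms contains a norm $\|\cdot\|$ whose unit sphere is smooth and positively curved. Let $\delta>0$ be small. On this sphere choose $N\ge c\,\delta^{-(b-1)/2}$ pairs of points $\pm x_i$, at mutual distances at least $C\sqrt\delta$. Let $p_i$ be the supporting functional at $x_i$. If $C$ is large, positive curvature gives $|p_i(x_j)|\le e^{-\delta}$ for $j\ne i$. For $S\subset\{1,\dots,N\}$, consider the norm
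$$\|x\|_S=\max\Big\{\|x\|,\ \max_{i\in S}e^\delta|p_i(x)|\Big\}.$$
Its value at $x_i$ is $e^\delta$ if $i\in S$, and $1$ otherwise. So these $2^N$ norms are $\delta$-separated. They lie within distance $\delta$ of $\|\cdot\|$, hence in our open set.

Now fix a finite atlas and a smooth metric $g_0$ on $\bar X$. For an integer $A\ge1$, let $\mathcal S_A$ be the set of norms $\|L\,\cdot\,\|_{st}$, where:
\begin{itemize}
\item the metric $g$ satisfies $g\ge g_0/A$ and has $C^k$ norm at most $A$;
\item the linear map $L$ and its inverse have norm at most $A$.
\end{itemize}
By the Kolmogorov--Tikhomirov theorem \cite{KT}, a bounded subset of $C^k$ in $m$ variables is covered by $\exp(O(\delta^{-m/k}))$ balls of radius $\delta$ for the uniform norm. If $e^{-2\delta}g\le g'\le e^{2\delta}g$, the stable norms of $g$ and $g'$ are at distance at most $\delta$. The choice of $L$, up to an error of order $\delta$, only adds a factor which is polynomial in $1/\delta$. Hence the closure of $\mathcal S_A$ is covered by $\exp(O(\delta^{-m/k}))$ closed balls of radius $\delta/3$.

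If $m/k<(b-1)/2$, this number is smaller than $2^N$ for small $\delta$. So $\mathcal S_A$ is nowhere dense, and the union over $A$ is meagre. This proves (ii).

Finally, there are countably many closed smooth manifolds up to diffeomorphism, and each has countably many $\Z^b$-coverings. For each of them, (ii) applies when $k$ is large. The last assertion follows from Baire's theorem. $\Box$

\section{Examples}

Here we prove Theorem \ref{cont}, and we use it to show that the bound $m>b$ is sharp for continuous metrics. The method is a variant of the corrugations of Nash \cite{Nas} and Kuiper \cite{Kui}. We keep fixed a norm $\|\cdot\|$ on $\R^b$.

Write the given torus as $T=\R^b/\Gamma_0$, where $\Gamma_0\subset\Gamma$ is the image of its fundamental group. Let $dx$ be the tautological $\R^b$-valued form on $T$. We use the following terms.
\begin{itemize}
\item A {\em short pair} $(g,\omega)$ is a smooth metric together with a smooth position form, such that $\|\omega(\xi)\|<|\xi|_g$ for $\xi\neq0$.
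\item A {\em sheet} is an embedding $f:T\to\bar X$ with $f^*\omega=dx$, which has a nowhere vanishing normal field.
\item A Euclidean metric $h$ on $\R^b$ is {\em dominant} if $\|x\|<|x|_h$ for $x\ne0$. A sheet has {\em type} $h$ if $f^*g=h$.
\end{itemize}
Any smooth position form restricts to $dx$ on the given torus, up to an exact form which we may subtract. Taking $g$ very large, we get a short pair with a sheet.

\begin{lem}\label{adjust}
Let $f$ be a sheet of a short pair. Let $h$ be dominant, with $e^{-\theta}f^*g\le h\le e^\theta f^*g$ for some $\theta>0$. We can modify the pair in any given neighbourhood of $f(T)$, changing $g$ by a factor between $e^{-2\theta}$ and $e^{2\theta}$, so that it stays short and $f$ becomes a sheet of type $h$. We can also arrange that $\omega=\pi^*dx$ near $f(T)$, where $\pi$ is the projection of a tubular neighbourhood whose fibres are orthogonal to $f(T)$.
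\end{lem}

\pf Let $\pi$ be the nearest point projection, $\rho$ the distance to $f(T)$, and $\omega_1=\pi^*dx$. Then $\omega_1-\omega=dw$, with $w=O(\rho)$. Along $f(T)$, the value $\omega_1(\xi)$ is the value of $\omega$ on the tangential part of $\xi$. So $(g,\omega_1)$ is short near $f(T)$.

Choose a cut-off $\chi(\rho)$ with small support, equal to $1$ near $0$, and such that $\sup\rho|\chi'(\rho)|$ is very small. (A slowly varying function of $\log\rho$ will do.) The form
$$\omega+d(\chi w)=(1-\chi)\omega+\chi\omega_1+w\,\chi'\,d\rho$$
gives a short pair, by convexity of the norm.

Next, along $f(T)$, replace the tangential part of $g$ by $h$ and keep its normal part. Extend this to a metric near $f(T)$. Since $h$ is dominant, $\omega_1$ is short for the new metric too, in a thin neighbourhood. We interpolate linearly with $g$ inside this neighbourhood. $\Box$

\begin{lem}\label{corr}
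Let $f$ be a sheet of type $h$, where $h$ is diagonal in a basis of $\Gamma\otimes\Q$. Let $h^+$ and $h^-$ be obtained from $h$ by doubling and by halving the length of one basis vector. If $h^-$ is dominant, we can modify the pair in any given neighbourhood of $f(T)$, changing $g$ by a factor arbitrarily close to $1$, so that it stays short and has a sheet of type $h^+$ in that neighbourhood.
\end{lem}

\pf By Lemma \ref{adjust} we may assume that $\omega=\pi^*dx$ near $f(T)$. We identify the tubular neighbourhood with a part of the normal bundle, and we fix a unit normal field $\nu$. Let $e$ be the $h$-unit vector in the chosen direction, and $\zeta=h(e,\cdot)$. As the basis is rational, $\lambda\zeta$ is well defined modulo $2\pi$ on $T$ for arbitrarily large $\lambda$.

Choose $a>0$ such that $\sqrt{1+a^2\cos^2}$ has mean value $2$. Since this mean is at least $2a/\pi$, we have $a\le\pi$. So there is a $2\pi$-periodic function $\sigma$ with
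$$1+\sigma'=\tfrac12\sqrt{1+a^2\cos^2}\in[\tfrac12,2].$$
Let $\chi$ be a cut-off function equal to $1$ near $f(T)$, with thin support and independent of $\lambda$. Define
$$f_\lambda=\frac a\lambda\sin(\lambda\zeta)\,\nu,\qquad\Psi(x)=x+\frac{\sigma(\lambda\zeta(x))}\lambda\,e,\qquad\omega_\lambda=\omega+d\Big(\chi\,\frac{\sigma(\lambda\zeta\circ\pi)}\lambda\Big)e .$$
Here $f_\lambda$ is a section of the normal bundle, and $\Psi$ is a diffeomorphism of $T$.

On the support of $\chi$, up to an error $O(1/\lambda)|\xi|_g$, the vector $\omega_\lambda(\xi)$ is obtained from $d\pi(\xi)$ by multiplying its $e$-component by a number in $[\frac12,2]$. The $h^-$-length of the latter vector is at most $|d\pi(\xi)|_h$. This is at most $|\xi|_g$, up to a factor which tends to $1$ as the support of $\chi$ shrinks. Since $h^-$ is dominant, $(g,\omega_\lambda)$ is short if the support is thin enough and $\lambda$ is large.

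For large $\lambda$ we have $f_\lambda^*\omega_\lambda=\Psi^*dx$, and
$$f_\lambda^*g=h+a^2\cos^2(\lambda\zeta)\,d\zeta^2+O(1/\lambda)=\Psi^*h^++O(1/\lambda).$$
Thus $f_\lambda\circ\Psi^{-1}$ is a sheet, with transverse field $\nu$, whose induced metric is $h^++O(1/\lambda)$. We conclude by Lemma \ref{adjust}. $\Box$

\subsection{End of the proof of Theorem \ref{cont}}
Cover the unit sphere of $\|\cdot\|$ by finitely many compact subsets $S$, each disjoint from some rational hyperplane. We treat all these subsets simultaneously. For each $S$, fix a rational basis $e_1,\dots,e_{b-1}$ of its hyperplane, with $\sum\|e_l\|\le1$.

For a rational vector $v$ near $S$ with $\|v\|<1$, and for $\eta>0$, define a Euclidean metric by
$$\Big|tv+\sum w_le_l\Big|^2_{h(v,\eta)}=(1+4\eta^2)\Big(t^2+\eta^{-2}\sum w_l^2\Big).$$
By the Cauchy--Schwarz inequality, $h(v,\eta)$ is dominant, and it stays so if the lengths of all the $e_l$ are halved. If $\|v-v'\|\le2\eta^2$, the metrics $h(v,\eta)$ and $h(v',\eta)$ differ by a factor $1+O(\eta)$.

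Let $\eta_j=2^{-j}\eta_0$, with $\eta_0$ small. Choose finite sets $F_j$ of rational vectors of norm less than $1$, at Hausdorff distance at most $\eta_j^2$ from $S$. We construct short pairs $(g_j,\omega_j)$ having disjoint sheets of types $h(v,\eta_j)$, one for each $S$ and each $v\in F_j$.

Notice that a sheet given by Lemma \ref{adjust} has as many disjoint parallel copies as we wish, namely the sections $\epsilon\nu$ for small $\epsilon$. These are sheets, and their induced metrics are arbitrarily close to that of the original. Together with Lemma \ref{adjust}, this settles the case $j=0$.

Assume that stage $j$ is done. For each $v'\in F_{j+1}$, choose $v\in F_j$ with $\|v-v'\|\le2\eta_j^2$, and take a separate parallel copy of the sheet of $v$. Then do the following:
\begin{itemize}
\item adjust this copy to type $h(v',\eta_j)$, by Lemma \ref{adjust};
\item double the lengths of $e_1,\dots,e_{b-1}$ one after the other, by Lemma \ref{corr};
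\item adjust the result to type $h(v',\eta_{j+1})$, from which it differs by a factor $1+O(\eta_j^2)$.
\end{itemize}
For different $v'$ these operations take place in disjoint neighbourhoods. Hence $g_{j+1}$ differs from $g_j$ by a factor $1+O(\eta_j)$, and the $g_j$ converge uniformly to a continuous Riemannian metric $g$. Their stable norms converge to that of $g$.

By Lemma \ref{calib}(i), the stable norm of $g_j$ is at least $\|\cdot\|$. By Lemma \ref{calib}(ii), applied to the curves $t\mapsto f(tv)$ in the sheets, it is at most $\sqrt{1+4\eta_j^2}$ on the sets $F_j$. So the stable norm of $g$ is $\|\cdot\|$. $\Box$

\begin{exmp}{\em One extra circle.}
Theorem \ref{cont} applies to $X=\R^b\times S^1$, so every norm on $\R^b$ is the stable norm of a continuous $\Z^b$-periodic metric on this space. For $b\ge2$ this fails on $X=\R^b$. Indeed, a parallelotope with a totally irrational vertex is excluded by Theorem \ref{dim}(i).
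\end{exmp}

\begin{exmp}{\em Homology in the least possible dimension.}
Let $\bar X$ be the quotient of $T^b\times\R/\Z$ by the free involution
$$(x_1,x_2,\dots,x_b,\theta)\longmapsto(x_1+\tfrac12,x_2,\dots,x_b,-\theta).$$
This is the product of a Klein bottle and $T^{b-1}$. It has dimension $b+1$ and first Betti number $b$. The torus $T^b\times\{\frac14\}$ embeds in it with trivial normal bundle, and the embedding is an isomorphism on $H_1(\,\cdot\,,\R)$. So every norm on $H_1(\bar X,\R)$ is the stable norm of a continuous metric. With Theorem \ref{dim}(i), this proves that $m_0(b)=b+1$.
\end{exmp}

\begin{exmp}{\em Irrational polytopes.}
Let $\bar X=T^b\times S^{m-b}$, with $m=65(k+2)b$. Theorem \ref{main} applies to its homology covering, so $m_k(b)\le65(k+2)b$. In particular, $\bar X$ carries $C^k$ metrics whose stable unit ball is any prescribed symmetric polytope, even one whose vertices are all totally irrational.
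\end{exmp}

\section{On periodic metrics up to bounded distance}

\noindent\textbf{Proof of Theorem \ref{periodic}.} (i) By Theorem \ref{main}, there is a $C^k$ metric on $\bar X$ whose stable norm is that of the action of $\Gamma$ on $Y$. By (\ref{bdt}), both $d(x_0,\gamma x_0)$ and $d_Y(y_0,\gamma y_0)$ differ from $\|\gamma\|_{st}$ by a bounded amount. The orbits are nets in $X$ and in $Y$, so the two spaces lie at finite Gromov--Hausdorff distance. The last assertion is the case where $Y$ is a normed space and $\Gamma$ is a lattice of translations.

\vspace{1mm}
(ii) Take a generic norm, as in the last assertion of Theorem \ref{dim}. Suppose that $(\R^b,\|\cdot\|)$ lies at finite Gromov--Hausdorff distance from a $\Z^b$-covering of a closed smooth Riemannian manifold. By (\ref{bdt}), it also lies at finite distance from $(\R^b,\|\cdot\|_{st})$. Rescaling and passing to the limit, we see that the two normed spaces are isometric, cp. \cite{Mik}. By the Mazur--Ulam theorem they are linearly isometric, which contradicts the choice of the norm. $\Box$

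\end{document}
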